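\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title[Cubic fields with given $3$-class group]{A positive proportion of cubic fields have any given $3$-class group, up to genus theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every finite abelian $3$-group $A$ and all large $k$, a positive proportion of cubic fields have $3$-class group $A\times(\Z/3)^k$. We also show that every $r\ge0$ is the exact $2$-rank of the class group for a positive proportion of quartic fields.
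\end{abstract}

\section{Introduction}

Which finite abelian $p$-groups are the $p$-class groups of many cubic fields? For $p\neq3$, the heuristics of Cohen--Lenstra, Cohen--Martinet and Malle predict that each group occurs for a positive proportion of them. At $p=2$, Bhargava \cite{Bh05} proved this for the trivial group. Bhargava, Shankar, Siad and Swaminathan \cite{BSSS} recently found $\gg X^{5/6}$ cubic fields of discriminant at most $X$ with $2$-rank exactly $1$.

The prime $3$ is excluded from the heuristics because genus theory contributes factors $\Z/3$. As in Gerth's treatment of quadratic fields at the prime $2$ \cite{Ge87}, the natural question is what can occur once such factors are set aside. This note shows that everything does, and with positive proportion.

\begin{theorem}\label{thm:main}
Let $A$ be a finite abelian $3$-group of rank $r$ and exponent $e$, and let $k\ge17\,e\,r(r+2)$. For each sign and all large $X$,
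\[
\#\{K\text{ cubic}\,:\,0<\pm\Disc\,K<X,\ \ \Cl_K[3^\infty]\cong A\times(\Z/3)^k\}\gg_{A,k}X .
\]
\end{theorem}

There are $\asymp X$ cubic fields in all, so this is the right order of magnitude. Throughout, fields are ordered by absolute discriminant, and ``positive proportion'' means positive lower density.

\begin{corollary}\label{cor}
Every finite abelian $3$-group is isomorphic to $3\,\Cl_K[3^\infty]$ for a positive proportion of real cubic fields, and for a positive proportion of complex cubic fields. In particular, for every $n$, a positive proportion of cubic fields have an ideal class of order $3^n$.
\end{corollary}

The fields we construct have exactly $r+k$ totally ramified primes congruent to $1$ modulo $3$, and hence genus number $3^{r+k}$ (see \cite{MT}). For them $3\,\Cl_K[3^\infty]$ is the $3$-part of the principal genus, which is the part of the class group that genus theory does not describe.

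The first step of our method also solves the exact $2$-rank problem of \cite{BSSS} one degree higher, for every rank.

\begin{theorem}\label{thm:quartic}
For every $r\ge0$, a positive proportion of quartic $S_4$-fields have class group of exact $2$-rank $1\cdot r$. This holds both among totally real fields and among fields with two real places. In particular, a positive proportion of quartic $S_4$-fields have odd class number.
\end{theorem}

Both theorems concern a prime dividing the degree, and both proofs use this. We prove nothing about cubic fields at primes $p\ne3$, and so do not reach their higher $2$-ranks. The proportions we obtain are very small, and we do not determine a limiting distribution.

For non-Galois cubic fields, Gerth \cite{Ge76} gave formulas for the $3$-rank. The case $A=0$ of Theorem \ref{thm:main} is close to what those formulas yield when combined with the theorem of Davenport--Heilbronn \cite{DH}. The whole $p$-class group modulo genus theory is understood for quadratic fields at $p=2$ and for cyclic fields of degree $p$, by the work of Smith \cite{Sm} and Koymans--Pagano \cite{KP}. Cyclic cubic fields, however, have density zero among cubic fields. Yahagi \cite{Ya} realised every finite abelian $p$-group as a $p$-class group, but in a degree depending on the group. We know of no earlier result that realises every group as in Corollary \ref{cor} in the full family of cubic fields.

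Let us describe the proof of Theorem \ref{thm:main}. We start from a quadratic field $F$ and build cubic fields with resolvent $F$. Their totally ramified primes come from a finite list which is fixed in advance, independently of $F$. Discriminants therefore grow by a bounded factor, and a positive proportion of the fields $F$ gives a positive proportion of cubic fields.

The class group of such a field is described by a matrix over $\Z_3$. We obtain it from Koch's presentation \cite{Ko} by Fox calculus, an idea which Morishita \cite{Mo} developed over $\Q$. Modulo $3$ its entries are residue symbols, and the Davenport--Heilbronn theorem lets us prescribe enough of them for most $F$. Its higher digits are higher linking invariants of the fixed primes in the varying field $F$. We know nothing about their distribution, and the Chebotarev arguments of \cite{Sm} do not apply to primes that stay fixed while the field varies.

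We make no attempt to control these invariants. Borrowing from \cite{Sm} the idea of a cube of primes, we let $n$ of the ramified primes take two values each. The unknown contribution to the $v$-th digit is then a polynomial in the $n$ choices whose degree grows \emph{linearly} in $v$. We arrange that the first digit is a sum of disjoint monomials, whose carries have degree growing \emph{exponentially} in $v$. The unknown terms cannot cancel the carries, and this forces every matrix to occur somewhere on the cube.

\section{Proofs}\label{sec:proofs}

Our analytic input is the count of fields with local conditions, in the form given in \cite[Theorem 1.3]{Bh14}; for cubic fields see also \cite[Theorem 8]{BST}. Let $d\le4$. For each place $v$ let $\Sigma_v$ be a set of \'etale $\Q_v$-algebras of degree $d$, and suppose that for large $p$ the set $\Sigma_p$ contains all algebras of discriminant not divisible by $p^2$. Then the number of $S_d$-fields of degree $d$ and absolute discriminant at most $X$, with completions in the $\Sigma_v$, is asymptotic to
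\begin{equation}\label{eq:mass}
\frac X2\sum_{L\in\Sigma_\infty}\frac1{\#\mathrm{Aut}\,L}\ \prod_p\Big(1-\frac1p\Big)\sum_{L\in\Sigma_p}\frac{|\Disc\,L|_p}{\#\mathrm{Aut}\,L}.
\end{equation}
(For $d=2$ each field is counted with weight $1/2$.) We also use the following consequence of \cite{NH}: among the quadratic fields of one sign in which finitely many given primes $p>3$ are split or inert as prescribed, those with class number prime to $3$ have lower density at least $1/2$.

\subsection{Polynomials on a cube}\label{sec:cube}

A function $f\colon\{0,1\}^n\to\Z_3$ is uniquely a multilinear polynomial in $\eps=(\eps_1,\dots,\eps_n)$, and so has a degree. We say that $f$ has \emph{type} $(a,b)$ if
\[
f=\sum_{v\ge0}3^vf_v\qquad\text{with}\qquad\deg f_v\le a+bv .
\]
A matrix has type $(a,b)$ if its entries do. A product of functions of types $(a,b)$ and $(a',b)$ has type $(a+a',b)$. The geometric series gives the following rule.
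\begin{itemize}
\item[$(\ast)$] Suppose that $M_0$ is invertible over $\Z_3$ at every point, that $\deg M_0^{-1}\le a$, and that $M_1$ has type $(c,b)$ with $b\le a+c$. Then $(M_0+3M_1)^{-1}$ has type $(a,a+c)$.
\end{itemize}

The next lemma is a top-coefficient argument of Chevalley--Warning type, in the spirit of \cite{Wi}.

\begin{lemma}\label{lem:cube}
Let $e$ be a power of $3$ and put $N=e-1$. Divide $n=8mN$ variables into blocks of $8$, indexed by $j\le m$ and $\nu\le N$, and let $\mu_{j\nu}$ be the product of the variables in a block. Suppose that $E_1,\dots,E_m$ have type $(8,15)$ and that
\[
E_j\equiv c_j+\sum_{\nu=1}^N\pm\mu_{j\nu}\pmod 3
\]
with $c_j$ constant. Then $(E_1,\dots,E_m)$ maps $\{0,1\}^n$ onto $(\Z/e)^m$.
\end{lemma}

\begin{proof}
Fix a target $(a_j)$. We can write
\[
E_j-a_j-1=c_j'+\sum_\nu\pm\mu_{j\nu}+\sum_{v\ge1}3^vZ_{jv},\qquad\deg Z_{jv}\le8+15v<8\cdot3^v,
\]
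with $c_j'$ constant. By Lucas's theorem, the coefficient of $z^N$ in $(1+z)^x\in\F_3[[z]]$ is $1$ if $x\equiv-1\pmod e$ and $0$ otherwise. So the indicator function of the condition $E_j\equiv a_j\pmod e$ is the coefficient of $z^N$ in
\[
(1+z)^{c_j'}\ \prod_\nu(1+z)^{\pm\mu_{j\nu}}\ \prod_{v\ge1}(1+z^{3^v})^{Z_{jv}} .
\]
For a monomial $\mu$ and $\gamma\in\Z_3$ we have $(1+t)^{\gamma\mu}=1+\mu\,((1+t)^\gamma-1)$ on the cube. Hence the coefficient of $z^i$ has degree at most $8i$ in the first product, and degree less than $8i$ in the second product when $i>0$. The indicator function is therefore $\pm\prod_\nu\mu_{j\nu}$ plus terms of degree less than $8N$. The product of the $m$ indicator functions then contains $\eps_1\cdots\eps_n$ with coefficient $\pm1$, so it is not identically zero.
\end{proof}

\subsection{Chebotarev on average}\label{sec:cheb}

Let $F$ be a quadratic field, with discriminant $\Delta_F$ and conjugation $x\mapsto\bar x$. Call $F$ \emph{good} if $F\neq\Q(\sqrt{-3})$ and its class number $h$ is prime to $3$. Call a prime $p>3$ \emph{admissible} for $F$ if either $p\equiv1\pmod3$ and $p$ splits in $F$, or $p\equiv2\pmod 3$ and $p$ is inert. Equivalently, $p$ splits in $\Q(\sqrt{-3\Delta_F})$.

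Each prime $p\equiv1\pmod3$ will come with a surjection $\ind_p\colon\F_p^\times\to\F_3$, independent of $F$. For an admissible prime $p$ we define a character $\kappa_p$ on the elements of $F^\times$ prime to $p$, as follows.
\begin{itemize}
\item If $p=\fp\bar\fp$ splits, put $\kappa_p(x)=\ind_p(x/\bar x\bmod\fp)$.
\item If $p$ is inert, let $\kappa_p$ be a surjection $(\cO_F/p)^\times\to\F_3$.
\end{itemize}
In both cases $\kappa_p(\bar x)=-\kappa_p(x)$, and the sign of $\kappa_p$ is at our disposal.

For a finite set $S$ of rational primes, let $W_S(F)$ be the group of $x\in F^\times/F^{\times3}$ such that $x\bar x$ is a cube and the valuation of $x$ is divisible by $3$ at every prime not above $S$. If $F$ is good then $|W_S(F)|\le3^{|S|+1}$. Every admissible $p\notin S$ gives an element $\kappa_p\in\Hom(W_S(F),\F_3)$.

\begin{lemma}\label{lem:cheb}
For every $S$ and $\delta>0$ there is an integer $n_0(S,\delta)$ with the following property. Let $\Sigma$ be any finite set of primes $>3$, and let $T\subset\Sigma\setminus S$ have at least $n_0(S,\delta)$ elements. Consider the quadratic fields of one sign for which all primes of $\Sigma$ are admissible. Among them, the good fields $F$ with
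\[
\{\pm\kappa_p:p\in T\}\neq\Hom(W_S(F),\F_3)
\]
have upper density at most $\delta$.
\end{lemma}

\begin{proof}
Put $\theta_p(x)=\cos(2\pi\kappa_p(x)/3)$. If a homomorphism $\varphi$ is missed, orthogonality gives
\[
\sum_{x\in W_S(F)}\cos(2\pi\varphi(x)/3)\sum_{p\in T}\theta_p(x)=0 .
\]
The term $x=1$ equals $|T|$. Hence some $x\ne1$ satisfies
\begin{equation}\label{eq:bias}
\Big|\sum_{p\in T}\theta_p(x)\Big|\ge3^{-|S|-1}|T|.
\end{equation}
The field $F(\mu_3,x^{1/3})$ contains a cubic field $L$ with quadratic resolvent $\Q(\sqrt{-3\Delta_F})$. It is totally ramified at most at $3$ and at primes of $S$, so $|\Disc\,L|\le c_S|\Delta_F|$. A prime $p\in\Sigma\setminus S$ splits completely in $L$ if $\theta_p(x)=1$, and is inert in $L$ if $\theta_p(x)=-1/2$. The field $L$ determines $F$.

By \eqref{eq:mass}, a cubic field is completely split at $p$ with probability $\frac16(1+p^{-1}+p^{-2})^{-1}$, and inert with twice this probability. The sum of the two is less than $\frac12(1+p^{-1})^{-1}$, which is the probability that $p$ is admissible for a quadratic field. Now consider the cubic fields with $|\Disc|\le c_SX$ that are completely split or inert at all primes of $\Sigma\setminus S$. Their number is asymptotically at most $C_S$ times the number of our quadratic fields with $|\Delta_F|\le X$, where $C_S$ does not depend on $\Sigma$. Among these cubic fields the $\theta_p$ are asymptotically independent, with mean $0$ and variance $1/2$. By Chebyshev's inequality, \eqref{eq:bias} holds for a proportion at most $9^{|S|+1}/|T|$ of them.
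\end{proof}

\subsection{Class groups along a cube of primes}\label{sec:matrix}

Let $F$ be good. Put $u=1$ if $F$ is imaginary. Put $u=2$ if $F$ is real, and then let $\eta$ be a fundamental unit. For an admissible split prime $p=\fp\bar\fp$, write $\fp^h=(\alpha)$ and put
\[
\pi_p=\alpha^h,\qquad s_p=\ind_p(\pi_p\bmod\bar\fp).
\]
Modulo cubes, $\pi_p$ has divisor $\fp$ and norm $p$.

Let $I$ be a finite set of \emph{positions}. Of these, $n$ are \emph{switches}, each with its own variable $\eps_w$, and the rest are \emph{fixed}. Suppose that each fixed position carries one prime and each switch $w$ carries two primes $p_w^0,p_w^1$. All these primes are to be distinct, admissible and congruent to $1$ modulo $3$, and we let $P$ be the set of them. A point $\eps\in\{0,1\}^n$ selects one prime $p_i(\eps)$ at each position, namely $p_w^{\eps_w}$ at the switch $w$. Let $P(\eps)$ be the set of selected primes.

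Let $Q=\{q_1,\dots,q_u\}$ consist of $u$ admissible primes congruent to $2$ modulo $3$. We make two assumptions.
\begin{enumerate}
\item[(a)] If $F$ is real, then $\kappa_{q_1}(\eta)=\kappa_{q_2}(\eta)=1$, and $\kappa_p(\eta)=\kappa_{q_2}(\pi_p)=0$ for all $p\in P$.
\item[(b)] For each $p\in P$, the element
\[
d_p=\kappa_{q_1}(\pi_p)+\sum_{p'\in P(\eps)\setminus\{p\}}\kappa_{p'}(\pi_p)
\]
is the same for all $\eps$ with $p\in P(\eps)$.
\end{enumerate}

\begin{lemma}\label{lem:matrix}
There are cubic fields $K_\eps$ of discriminant $\Delta_F\prod_{p\in P(\eps)\cup Q}p^2$, and matrices $M,B$ of shape $(I\sqcup Q)\times I$ and $C,D$ of shape $I\times I$, with the following properties.
\begin{enumerate}
\item[(i)] The entries of $M,B,C,D$ are functions of $\eps$ of type $(3,2)$.
\item[(ii)] Let $i\ne j$ be positions, let $p=p_i(\eps)$ and $p'=p_j(\eps)$, and let $q\in Q$. Then modulo $3$,
\begin{gather*}
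M_{ij}\equiv-\ind_{p'}(p),\qquad M_{ii}\equiv d_p+s_p,\qquad M_{qi}\equiv-\ind_{p}(q),\\
D_{ij}\equiv-\kappa_{p'}(\pi_p),\qquad D_{ii}\equiv d_p .
\end{gather*}
\item[(iii)] If $D(\eps)$ is invertible over $\Z_3$, then $\Cl_{K_\eps}[3^\infty]$ is the quotient of $\Z_3^I$ by the row span of $3R(\eps)$, where $R=M+3BD^{-1}C$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The Galois group.} Let $\mathcal S$ be the set of primes of $F$ above $P\cup Q$; their norms are $1$ modulo $3$. Let $F_{\mathcal S}$ be the maximal pro-$3$ extension of $F$ unramified outside $\mathcal S$, and put $G=\Gal(F_{\mathcal S}/F)$. For $\fq\in\mathcal S$ let $\ind_\fq$ be the character of the residue field given by $\ind_p$ if $\fq\mid p\in P$, and by $\kappa_q$ if $\fq=q\in Q$. Choose a generator $\tau_\fq$ of inertia which corresponds, under the Artin map, to a local unit with $\ind_\fq=1$. Choose a Frobenius lift $y_\fq$ in the same decomposition group.

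Since $3\nmid h$, class field theory and (a) show that the $\tau_\fq$ with $\fq\ne q_2$ form a basis of $G/G^3[G,G]$. In the real case $\tau_{q_2}\equiv\tau_{q_1}^{-1}$ in this quotient. Let $\Phi$ be the free pro-$3$ group on symbols $x_\fq$, $\fq\neq q_2$, mapped onto $G$ by $x_\fq\mapsto\tau_\fq$.

By (a) and $3\nmid h$, an element of $F^\times$ which generates the cube of an ideal and is a cube locally at $\mathcal S$ is a cube. Under this hypothesis Koch's theorem \cite[Chapters 6 and 11]{Ko} states that $H^2(G,\F_3)$ injects into the sum of the local groups $H^2$ at $\mathcal S$. Consequently the kernel of $\Phi\to G$ is normally generated by the tame relators
\begin{equation}\label{eq:rel}
y_\fq\,\tau_\fq\,y_\fq^{-1}\,\tau_\fq^{-\mathrm N\fq}\qquad(\fq\in\mathcal S),
\end{equation}
formed with any lifts of $\tau_\fq$ and $y_\fq$ to $\Phi$. We lift $\tau_\fq$ to $x_\fq$ for $\fq\ne q_2$.

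Fix an involution $\sigma\in\Gal(F_{\mathcal S}/\Q)$. We make our choices compatible with it. For $p\in P$, take $\tau_{\bar\fp}$ and $y_{\bar\fp}$ to be the $\sigma$-conjugates of $\tau_\fp$ and $y_\fp$. For $q\in Q$, Sylow's theorem lets us choose a decomposition group containing $\sigma$. Then $\sigma$ inverts $\tau_q$, because $q\equiv-1\pmod3$. An involution of a pro-$3$ group has a fixed point in every stable coset of a stable closed subgroup, so we may take $y_q$ fixed by $\sigma$. Let $\sigma$ act on $\Phi$ by $x_\fp\leftrightarrow x_{\bar\fp}$ and $x_{q_1}\mapsto x_{q_1}^{-1}$. Lift the $y_\fq$ to $\Phi$ so that $y_{\bar\fp}=\sigma(y_\fp)$ and $\sigma(y_q)=y_q$.

Apply the reciprocity law to $\pi_p$ and to $q$. We may multiply $y_\fp$ by any power of $\tau_\fp$, so we can arrange that in $G/G^3[G,G]$, written additively,
\begin{equation}\label{eq:frob}
y_\fp=(d_p-s_p)\tau_\fp-\sum_{\fq\neq\fp}\ind_\fq(\pi_p)\,\tau_\fq,\qquad y_q=-\sum_{p\in P}\ind_p(q)\,(\tau_\fp+\tau_{\bar\fp}).
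\end{equation}
None of these choices depends on $\eps$.

\emph{The fields.} Define $\chi=\chi_\eps\colon G\to\F_3$ by $\chi(\tau_{q_1})=1$, by $\chi(\tau_\fp)=-\chi(\tau_{\bar\fp})=1$ for $p\in P(\eps)$, and by $\chi(\tau_\fp)=\chi(\tau_{\bar\fp})=0$ for the other $p\in P$. Then $\chi\circ\sigma=-\chi$, so $\chi$ cuts out an $S_3$-extension $\widetilde K$ of $\Q$. It is ramified over $F$ exactly above $P(\eps)\cup Q$. Let $K_\eps$ be the subfield fixed by $\sigma$; it has the stated discriminant. By \eqref{eq:frob}, (a) and (b), we have $\chi(y_\fq)=0$ for every $\fq$ above $P(\eps)\cup Q$.

\emph{The class group.} Let $H$ be the Hilbert $3$-class field of $\widetilde K$. Then $\Gal(H/F)$ is the largest quotient of $G$ in which $\ker\chi$ is abelian and each $\tau_\fq$ has the same order as $\chi(\tau_\fq)$.

Let $\omega$ be a primitive cube root of unity, and put $\cO=\Z_3[\omega]$ and $\lambda=\sqrt{-3}$. Let $Y$ be the free $\cO$-module on symbols $b_\fq$, for $\fq$ above $P(\eps)$, and put $b_\fq=0$ for all other $\fq$. Consider the surjection
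\begin{equation}\label{eq:meta}
\Phi\to Y\rtimes\langle\omega\rangle,\qquad x_\fq\mapsto(b_\fq,\omega^{\chi(x_\fq)}).
\end{equation}
This is the largest quotient of $\Phi$ in which $\ker\chi$ is abelian and each $x_\fq$ has the same order as $\chi(x_\fq)$. Indeed, in such a quotient $\ker\chi$ is generated, as a module over $\Z_3[\langle x_{q_1}\rangle]$, by the elements $x_\fq x_{q_1}^{-\chi(x_\fq)}$ with $\fq$ above $P(\eps)$. The relation $x_\fq^3=1$ says that $1+x_{q_1}+x_{q_1}^2$ kills this element.

Every element of $Y\rtimes\langle\omega\rangle$ outside $Y$ has order $3$; this applies in particular to the image of $\tau_{q_2}$. For $\fq$ above $P(\eps)\cup Q$, the image $Y_\fq$ of $y_\fq$ lies in $Y$, and the relator \eqref{eq:rel} maps to a unit times $\lambda Y_\fq$. The other relators map to the identity. Hence
\[
\Cl_{\widetilde K}[3^\infty]\cong Y\Big/\sum_\fq\lambda\,\cO\,Y_\fq .
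\]
The involution $\sigma$ acts semilinearly on $Y$, with $\sigma\lambda=-\lambda$ and $\sigma b_\fp=b_{\bar\fp}$. Since $[\widetilde K:K_\eps]=2$, the fixed part of this quotient is $\Cl_{K_\eps}[3^\infty]$.

For the prime $p$ selected at position $j$, put $f_j=b_\fp+b_{\bar\fp}$ and $g_j=b_\fp-b_{\bar\fp}$. The fixed part of $Y$ has $\Z_3$-basis $f_j,\lambda g_j$. For $p=p_i(\eps)$ and $q\in Q$, define the entries of our matrices, which lie in $\Z_3$, by
\begin{gather*}
Y_\fp+Y_{\bar\fp}=\sum_j(M_{ij}f_j+B_{ij}\lambda g_j),\qquad Y_q=\sum_j(M_{qj}f_j+B_{qj}\lambda g_j),\\
Y_\fp-Y_{\bar\fp}=\sum_j(C_{ij}\lambda f_j+D_{ij}g_j).
\end{gather*}
The fixed part of $\sum\lambda\cO Y_\fq$ is spanned by the elements $3(Y_\fp+Y_{\bar\fp})$, $3Y_q$ and $\lambda(Y_\fp-Y_{\bar\fp})$. So $\Cl_{K_\eps}[3^\infty]$ is presented by the rows of
\[
\begin{pmatrix}3M&3B\\-3C&D\end{pmatrix}.
\]
Eliminating the generators $\lambda g_j$ gives (iii). Modulo $\lambda$, the coefficient of $b_{\fq'}$ in $Y_\fq$ is the coefficient of $\tau_{\fq'}$ in \eqref{eq:frob}. This gives (ii), since $d_p-2s_p=d_p+s_p$ in $\F_3$.

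\emph{Dependence on $\eps$.} Let $\Lambda$ be the power series ring over $\Z_3$ in commuting variables $t_\fq$, one for each generator of $\Phi$. The map \eqref{eq:meta} is a specialisation of the single homomorphism
\[
\Phi\to\Big(\bigoplus_\fq\Lambda\tilde b_\fq\Big)\rtimes\Lambda^\times,\qquad x_\fq\mapsto(\tilde b_\fq,1+t_\fq).
\]
Thus the coefficient of $b_{\fq'}$ in $Y_\fq$ is a power series independent of $\eps$, evaluated at $t_{\mathfrak r}=\omega^{\chi_\eps(x_{\mathfrak r})}-1$. Each of these values is $\lambda$ times a function of $\eps$ of degree at most $1$. Selecting the primes at the row position and at the column position adds at most $2$ to the degree. Each coefficient therefore has the form $\sum_l\lambda^l\phi_l(\eps)$, with $\phi_l$ an $\cO$-valued function of degree at most $l+2$. As $\lambda^2=-3$, both of its components in $\cO=\Z_3\oplus\Z_3\lambda$ have type $(3,2)$. This proves (i).
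\end{proof}

\subsection{Cubic fields}\label{sec:cubic}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix the sign, and with it $u$. Put $N=e-1$. For the moment regard $Q$ as a set of $u$ symbols.

\emph{Step 1: a directed graph.} Begin with a set $I_0$ of $r$ fixed positions. For each $a\in I_0\sqcup Q$, each $c\in I_0$ and each $\nu\le N$, add $17$ new positions forming a chain
\[
a\to v_0\to w_1\to v_1\to w_2\to\dots\to w_8\to v_8\to c,
\]
in which the $w_l$ are switches and the $v_l$ are fixed. This adds $17Nr(r+u)\le k$ positions. Add isolated fixed positions until the set $I$ of all positions has $r+k$ elements. There are $n=8Nr(r+u)$ switches, which we number from $1$ to $n$.

\emph{Step 2: a list of primes independent of $F$.} By Ramsey's theorem, choose $\ell$ so that every $9$-colouring of the pairs in $\{1,\dots,\ell\}$ has a monochromatic subset of size $2n+1$. We use three kinds of \emph{labels}, totally ordered with the kinds in the following order:
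\begin{enumerate}
\item pairs $(i,J)$, where $i$ is a fixed position and $J\subset\{1,\dots,\ell\}$ has $2n$ elements;
\item the integers $1,\dots,\ell$, in their usual order;
\item pairs $(q,J)$, where $q\in Q$ and $J$ is as before.
\end{enumerate}
For each $J=\{j_1<\dots<j_{2n}\}$, draw a copy of the graph of Step 1 on the labels. In it, a fixed position or element of $Q$ is represented by its pair with $J$, and the $w$-th switch is represented by $j_{2w}$. Draw no other arrows. Let $\delta$ be the reciprocal of four times the number of labels.

Going through the labels $x$ in order, choose disjoint sets $T_x$ of primes $>3$ with $|T_x|=n_0(S_x,\delta)$, where $S_x$ is the union of the earlier sets. The primes are to be $1$ modulo $3$ for the first two kinds of label, and $2$ modulo $3$ for the third. We require that, whenever $p\in T_x$ and $p'\in T_y$ with $x\neq y$ and $p'\equiv1\pmod3$,
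\begin{equation}\label{eq:links}
\ind_{p'}(p)=\begin{cases}-1&\text{if }x\to y,\\0&\text{otherwise.}\end{cases}
\end{equation}
For the third kind this is possible by Dirichlet's theorem. For the first two kinds it is possible by Chebotarev's theorem: over $\Q(\mu_3)$, the field generated by cube roots of the earlier primes is linearly disjoint from every cyclotomic field. For each new prime $p'$ we take $\ind_{p'}$ to be the cubic residue character of the prime of $\Q(\mu_3)$ that Chebotarev's theorem provides.

Let $\Sigma$ be the union of the $T_x$. The quadratic fields of our sign for which all of $\Sigma$ is admissible have positive density. By \cite{NH} and Lemma \ref{lem:cheb}, a subset of them of relative lower density at least $1/4$ consists of good fields $F$ with
\begin{equation}\label{eq:all}
\{\pm\kappa_p:p\in T_x\}=\Hom(W_{S_x}(F),\F_3)\qquad\text{for every label }x.
\end{equation}
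We will show that each such $F$ is the resolvent of a cubic field $K$ with the required class group and with $\Disc\,K=\Delta_Ff^2$, where $f\mid\prod_{p\in\Sigma}p$. Since $\Sigma$ does not depend on $F$, this proves the theorem.

\emph{Step 3: a cube of primes for $F$.} For each label $x$ of the first two kinds, use \eqref{eq:all} to choose $p_x\in T_x$ such that $\kappa_{p_x}$ vanishes on $W_{S_x}(F)$. Since $\kappa(\pi_p/\bar\pi_p)=-\kappa(\pi_p)$ for each of our characters $\kappa$, we get
\begin{equation}\label{eq:tri}
\kappa_{p_y}(\pi_{p_x})=0\qquad\text{whenever $x$ precedes $y$}.
\end{equation}
If $F$ is real we also get $\kappa_{p_x}(\eta)=0$.

Colour each pair $j<j'$ in $\{1,\dots,\ell\}$ by $(\kappa_{p_j}(\pi_{p_{j'}}),s_{p_j})$. Take a monochromatic set of size $2n+1$ and discard its largest element. This leaves a set $J=\{j_1<\dots<j_{2n}\}$ on which $s_{p_j}$ is constant, and on which $\kappa_{p_j}(\pi_{p_{j'}})$ is constant for $j<j'$. Give the fixed position $i$ the prime $p_{(i,J)}$. Give the $w$-th switch the primes $p_w^0=p_{j_{2w-1}}$ and $p_w^1=p_{j_{2w}}$. This defines $P$.

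For $p\in P(\eps)$, consider the sum $\sum_{p'\in P(\eps)\setminus\{p\}}\kappa_{p'}(\pi_p)$. By \eqref{eq:tri}, only primes $p'$ preceding $p$ contribute. If $p$ sits at a fixed position, these all sit at fixed positions. If $p$ sits at a switch, they are the primes at the fixed positions together with one prime from each earlier switch, and the latter all contribute the same constant. In both cases the sum is independent of $\eps$. So (b) holds for any choice of $q_1$.

The elements $\pi_p/\bar\pi_p$ for $p\in P$, together with $\eta$ if $F$ is real, are independent modulo cubes. By \eqref{eq:all} we may therefore choose the primes of $Q$ from the sets $T_{(q,J)}$ so that (a) holds and so that
\[
d_p=s_p\ \text{ if }s_p\ne0,\qquad d_p=1\ \text{ if }s_p=0\qquad(p\in P).
\]
Then $d_p$ and $d_p+s_p$ are both nonzero, and they are the same for the two primes of any switch. We apply Lemma \ref{lem:matrix}.

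\emph{Step 4: degrees.} By \eqref{eq:tri}, $D$ is triangular modulo $3$, with constant nonzero diagonal. In particular $D(\eps)$ is always invertible. By the choice of $J$, an entry of $D$ modulo $3$ can vary with $\eps$ only if its row is a switch and its column is fixed, and then it has degree at most $1$. Thus $D=D'+Z+3D_1$, where:
\begin{itemize}
\item $D'$ is constant, invertible, and block diagonal for the division of $I$ into fixed positions and switches;
\item $Z$ has degree at most $1$ and is supported on switch rows and fixed columns;
\item $D_1$ has type $(5,2)$.
\end{itemize}
The inverse of $D'+Z$ is $D'^{-1}-D'^{-1}ZD'^{-1}$, which has degree at most $1$. By $(\ast)$, $D^{-1}$ has type $(1,6)$, and so $BD^{-1}C$ has type $(7,6)$.

By \eqref{eq:links}, $M$ is congruent modulo $3$ to the following matrix $M_0$. Its diagonal entries are constants $\pm1$. Its entry at an arrow of the graph is $\eps_w$ if the arrow meets the switch $w$, and is $1$ if the arrow meets no switch. Its other entries are $0$. We conclude that
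\[
R=M_0+3R_1\qquad\text{with $R_1$ of type }(7,6).
\]

Divide the rows of $R$ into $I_0\sqcup Q$ and $I\setminus I_0$, and the columns into $I_0$ and $I\setminus I_0$. Write accordingly
\[
R=\begin{pmatrix}R_{00}&R_{01}\\R_{10}&R_{11}\end{pmatrix}.
\]
The lower right block of $M_0$ is a direct sum of bidiagonal matrices with unit diagonal, one for each chain or isolated position. Each summand involves at most $8$ variables, so the inverse of this block has degree at most $8$. By $(\ast)$, $R_{11}^{-1}$ has type $(8,15)$. The other three blocks of $M_0$ are constant, so $R_{00}$, $R_{01}$ and $R_{10}$ have type $(0,15)$. Hence the $(r+u)\times r$ matrix
\[
E=R_{00}-R_{01}R_{11}^{-1}R_{10}
\]
has type $(8,15)$. In the inverse of the summand belonging to a chain, the $(v_0,v_8)$ entry is $\pm\prod_l\eps_{w_l}^2=\pm\prod_l\eps_{w_l}$. So modulo $3$, the entry $E_{ac}$ is a constant plus a sum of such terms, one for each of the $N$ chains from $a$ to $c$.

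\emph{Step 5: conclusion.} By Lemma \ref{lem:cube}, $E(\eps)$ takes every value modulo $e$. Write $A=\prod_{i\le r}\Z/3^{a_i}$ with all $a_i\ge1$. Choose $\eps$ so that $3E(\eps)$ is congruent modulo $3e$ to $\mathrm{diag}(3^{a_1},\dots,3^{a_r})$ followed by $u$ zero rows. Let $A'$ be the quotient of $\Z_3^r$ by the rows of $3E(\eps)$. Then $A'/3eA'\cong A$ is killed by $e$. Nakayama's lemma gives $eA'=0$, so $A'\cong A$.

Row and column operations over $\Z_3$ reduce $R(\eps)$ to the direct sum of $E(\eps)$ and the $k\times k$ identity matrix. Lemma \ref{lem:matrix}(iii) now gives $\Cl_{K_\eps}[3^\infty]\cong A\times(\Z/3)^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every finite abelian $3$-group has the form $3A$. Apply Theorem \ref{thm:main} to $A$.
\end{proof}

\subsection{Quartic fields}\label{sec:quartic}

Let $K$ be a non-Galois cubic field. Let $V\subset S_4$ be the Klein group, regarded as a self-dual Galois module through the action of $S_3$ attached to $K$. The nonzero classes $c\in H^1(\Q,V)$ correspond bijectively to the quartic $S_4$-fields $L_c$ with cubic resolvent $K$. The ratio $\Disc\,L_c/\Disc\,K$ is a product of local factors, and the factor is $1$ wherever $c$ is unramified.

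Prescribe the completions of $K$ at a finite set $\Sigma\ni\infty$ of places. For $v\in\Sigma$ choose a subset $\Lambda_v\subset H^1(\Q_v,V)$ stable under $\mathrm{Aut}(K\otimes\Q_v)$. As $K$ varies, the average number of nonzero classes that are unramified outside $\Sigma$ and lie in $\Lambda_v$ for $v\in\Sigma$ is
\begin{equation}\label{eq:avg}
\prod_{v\in\Sigma}\frac{|\Lambda_v|}{|H^0(\Q_v,V)|}.
\end{equation}
This is the quotient of \eqref{eq:mass} for $d=4$ by \eqref{eq:mass} for $d=3$. Indeed, each local class is represented by $4/|H^0|$ cocycles, and the unramified classes number $|H^0|$. The discriminant weights cancel because we order by $\Disc\,K$.

Say that $K$ is \emph{partially ramified} at an odd prime $p$ if $K\otimes\Q_p=\Q_p\times K'$ with $K'$ a ramified quadratic field. Then $H^1(\Q_p,V)=K'^\times/K'^{\times2}$ has order $4$, and $H^0(\Q_p,V)$ has order $2$. The unramified classes form a line, which we identify with $\F_2$. Each of the two ramified classes pairs nontrivially with this line, and defines a totally ramified quartic extension of $\Q_p$.

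\begin{proof}[Proof of Theorem \ref{thm:quartic}]
Fix distinct primes $q_1,\dots,q_r\equiv1\pmod4$ and a large finite set $T$ of primes congruent to $3$ modulo $4$. Let $K$ range over the cubic fields of one signature which are inert at $2$ and have prescribed partially ramified completions at the $q_i$ and at $T$. Choose a ramified class $x_i\in H^1(\Q_{q_i},V)$ for each $i$.

Let $W_0\subset H^1(\Q,V)$ consist of the classes which lie in $\langle x_i\rangle$ at $q_i$, vanish at $\infty$, and are unramified elsewhere. By \eqref{eq:avg}, the average of $|W_0|-1$ is at most $1/2$. So $W_0=0$ for at least half of the fields $K$.

Let $W$ consist of the classes unramified at all primes other than $2$ and the $q_i$. Each $p\in T$ gives a linear form $b\mapsto b_p\in\F_2$ on $W$. By \eqref{eq:avg}, the average of $|W|$ is at most a constant $C_r$ independent of $T$. Moreover, as $b$ runs over the nonzero elements of $W$ and $K$ varies, the vector $(b_p)_{p\in T}$ is uniformly distributed.

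Suppose that $|W|\le10C_r$, which fails for at most a tenth of the fields. If some linear form on $W$ comes from no $p\in T$, then, as in Lemma \ref{lem:cheb}, some $b\ne0$ has $|\sum_{p\in T}(-1)^{b_p}|\ge|T|/(10C_r)$. By Chebyshev's inequality this happens for a proportion $O_r(1/|T|)$ of the fields. So for large $T$, a positive proportion of the fields $K$ have $W_0=0$ and have every linear form on $W$ coming from $T$. Fix such a $K$.

Choose $p\in T$ such that $b_p=\sum_i\langle x_i,b\rangle_{q_i}$ for all $b\in W$, where the brackets denote the local Tate pairings. By Poitou--Tate duality there is a class $c$ which equals $x_i$ at $q_i$, vanishes at $2$ and $\infty$, is ramified at $p$, and is unramified elsewhere. (This use of one auxiliary prime is in the style of \cite{GM}.) The field $L=L_c$ has discriminant $p^2\prod q_i^2\cdot\Disc\,K$, which is a bounded multiple of $\Disc\,K$. It is totally real if $K$ is, and has two real places otherwise. It remains to show that $\Cl_L$ has $2$-rank $r$.

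Let $U=\F_2^4$ be the permutation module of $L$. Let $U_1\subset U_3\subset U$ be the submodules of constant vectors and of vectors with sum zero, so that $U_3/U_1=V$. The connecting map of $0\to U_3\to U\to\F_2\to0$, followed by projection to $V$, sends $1$ to $c$.

Let $\beta\in H^1(L,\F_2)=H^1(\Q,U)$ be unramified at all places, including the infinite ones. Its image in $H^1(\Q,\F_2)$ is unramified, hence zero. So $\beta$ lifts to $H^1(\Q,U_3)$, and the lift projects to a class $b\in H^1(\Q,V)$, well defined up to adding $c$. On any subgroup where $\beta$ vanishes, or more generally comes from $U_1$, the class $b$ restricts to a multiple of $c$. Hence $b$ vanishes at $\infty$ and is unramified wherever $c$ is.

At $v\in\{p,q_1,\dots,q_r\}$ the field $L$ is totally ramified. There $\beta$ is the restriction of an unramified character of $\Q_v$, so it comes from $U_1$, and $b_v\in\langle c_v\rangle$. After adding $c$ if necessary we have $b_p=0$, and then $b\in W_0=0$. Thus $\beta$ comes from $U_1$ globally. That is, it cuts out $L(\sqrt m)$ for some $m$ equal to $1$ or to a fundamental discriminant.

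At a prime where $c$ is unramified, inertia fixes a root of $L$, so that prime does not divide $m$. Since $L$ has a real place, $m>0$. Since $p\equiv3\pmod4$, it follows that $m$ is a product of some of the $q_i$. Conversely each $L(\sqrt{q_i})/L$ is unramified, by Abhyankar's lemma. These extensions are independent because $L$ has no quadratic subfield. So $\Cl_L$ has $2$-rank exactly $r$.
\end{proof}

\begin{thebibliography}{BSSS}

\bibitem[Bh05]{Bh05} M.~Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. 162 (2005), 1031--1063.

\bibitem[Bh14]{Bh14} M.~Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem[BSSS]{BSSS} M.~Bhargava, A.~Shankar, A.~Siad and A.~Swaminathan, \emph{The existence of infinitely many cubic fields with class group of exact $2$-rank $1$}, arXiv:2602.06894.

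\bibitem[BST]{BST} M.~Bhargava, A.~Shankar and J.~Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. 193 (2013), 439--499.

\bibitem[DH]{DH} H.~Davenport and H.~Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A 322 (1971), 405--420.

\bibitem[Ge76]{Ge76} F.~Gerth III, \emph{Ranks of $3$-class groups of non-Galois cubic fields}, Acta Arith. 30 (1976), 307--322.

\bibitem[Ge87]{Ge87} F.~Gerth III, \emph{Extension of conjectures of Cohen and Lenstra}, Exposition. Math. 5 (1987), 181--184.

\bibitem[GM]{GM} G.~Gras and A.~Munnier, \emph{Extensions cycliques $T$-totalement ramifi\'ees}, Publ. Math. Besan\c con (1998).

\bibitem[Ko]{Ko} H.~Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem[KP]{KP} P.~Koymans and C.~Pagano, \emph{On the distribution of $\mathrm{Cl}(K)[l^\infty]$ for degree $l$ cyclic fields}, J. Eur. Math. Soc. 24 (2022), 1189--1283.

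\bibitem[MT]{MT} K.~McGown and A.~Tucker, \emph{Statistics of genus numbers of cubic fields}, arXiv:1611.07088.

\bibitem[Mo]{Mo} M.~Morishita, \emph{Knots and primes}, Springer, 2012.

\bibitem[NH]{NH} J.~Nakagawa and K.~Horie, \emph{Elliptic curves with no rational points}, Proc. Amer. Math. Soc. 104 (1988), 20--24.

\bibitem[Sm]{Sm} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.

\bibitem[Wi]{Wi} R.~M.~Wilson, \emph{A lemma on polynomials modulo $p^m$ and applications to coding theory}, Discrete Math. 306 (2006), 3154--3165.

\bibitem[Ya]{Ya} O.~Yahagi, \emph{Construction of number fields with prescribed $l$-class groups}, Tokyo J. Math. 1 (1978), 275--283.

\end{thebibliography}

\end{document}
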